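# Friedman's theorem for every degree sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the configuration model is almost Ramanujan for every degree sequence. If all degrees are at least $\delta\ge2$, then with high probability every nontrivial eigenvalue of the random walk has modulus at most $2\sqrt{\delta-1}/\delta+o(1)$. This answers a question of Jardón-Sánchez and Tóth. It follows from a strong convergence theorem that identifies all outliers of all local operators on bounded-degree coloured configuration models. As a second application, the minimum-bisection semidefinite program on a sparse Erdős–Rényi graph has a limit, and vector-valued local algorithms approach it. The proof rests on a version, for random matchings, of the cyclic monotone independence of Collins, Hasebe and Sakuma.

## 1. Introduction

Let $d_1,\dots,d_n\ge1$ have even sum $N$. The *configuration model* gives vertex $i$ exactly $d_i$ half-edges and matches all half-edges uniformly at random. Let $A$ be the adjacency matrix, with loops counted twice. Put $\mathbf d=(d_i)$ and $D=\operatorname{diag}(\mathbf d)$, and let $1=\omega_1\ge\dots\ge\omega_n$ be the eigenvalues of $D^{-1}A$. We write "whp" for "with probability tending to one".

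### Previous results

For $d$-regular graphs, Friedman [F] proved Alon's conjecture that $\max(\omega_2,|\omega_n|)\to2\sqrt{d-1}/d$. Other proofs are in [B, CGTV], and the edge fluctuations are determined in [HMY]. Bordenave and Collins [BC] extended the theorem to random lifts and to all polynomials in random permutations. Bowen [Bo] recently treated a regular block model, where a Koopman representation contributes outliers. In all these results the limiting operator on the tree is deterministic.

For irregular degrees the limit is a random tree, the unimodular Galton–Watson tree. There are results for the non-backtracking matrix of Erdős–Rényi graphs [BLM] and for directed graphs [C]. For the undirected walk with a bounded limiting degree law of minimum $\delta\ge2$, the limiting spectral measure has edge $2\sqrt{\delta-1}/\delta$; see Dogon and Maor [DM, Theorem 1.4]. As they note, this bounds $\omega_2$ from below but does not prove its convergence when $\delta\ge3$.

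Jardón-Sánchez and Tóth [JT, §6] ask whether the configuration model with a fixed degree distribution is almost Ramanujan whp. They also ask whether the Bernoulli graphing of its limit is Ramanujan [JT, Question 6.2].

### New results

We answer both questions positively.

**Theorem 1.** Take any degree sequences with $N\to\infty$. For fixed $t\ge1$ and $\varepsilon>0$, whp
$$\pm\Big(A-\frac{\mathbf d\mathbf d^{\mathsf T}}N\Big)\preceq tI+\frac{D-I}{t}+\varepsilon D .$$

**Corollary 2.** Fix $\delta,\Delta\ge2$. The following hold, with $o(1)$ meaning convergence to zero in probability.

1. If all $d_i\ge\delta$, then $\max(\omega_2,|\omega_n|)\le2\sqrt{\delta-1}/\delta+o(1)$.
2. If all $d_i\le\Delta$, every eigenvalue of $A$ except the largest has modulus at most $2\sqrt{\Delta-1}+o(1)$.
3. If all $d_i\ge\delta\ge3$, the second smallest eigenvalue of $D-A$ is at least $\delta-2\sqrt{\delta-1}-o(1)$.

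Each bound is the limit in probability if the vertices of the relevant extreme degree carry a fraction of the half-edges bounded away from zero. Moreover, the Bernoulli graphing of a bounded-degree unimodular Galton–Watson tree of minimum degree $\delta$ is Ramanujan.

If $\sum d_i^2=O(N)$, the model is simple with probability bounded below [J]. The finite-graph statements then also hold for the uniform simple graph with these degrees.

The general result behind Theorem 1 is Theorem 3 in §2. The application to semidefinite programs is Theorem 9 in §7. Unlike [CGTV, Bo], we obtain no rates of convergence.

### The idea

Collins, Hasebe and Sakuma [CHS], building on Shlyakhtenko [S], treat the discrete part of a spectrum as a separate object, measured by the unnormalised trace. Their cyclic monotone independence says that an independent, unitarily invariant matrix acts as its mean when placed between matrices with discrete spectrum. Lemma 4 proves such a rule for a random matching placed between subspaces of dimension $o(n)$.

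We apply this rule to the unknown outliers themselves. Cut a small random fraction of the edges. The cut graph has only $o(n)$ outliers, and the cut half-edges are matched uniformly. It follows that the messages an outlier eigenvector sends across an edge, in the two directions, are uncorrelated. Outside the spectrum of the tree, uncorrelated centred messages contract to zero.

We also borrow local resampling from [BHY], local limits of eigenvectors from [BS], the resolvent-weighted non-backtracking recursion from the cavity method and [BC], and linearisation from [P]. We do not assume Friedman's theorem or the theorem of [BC].

## 2. The strong convergence theorem

**The model.** Fix finitely many vertex *types*, each with its own finite nonempty set of *ports*. Each port has a *colour*. The set of colours that occur carries an involution $c\mapsto\bar c$.

A *configuration* is a set of typed vertices, each with one half-edge per port, together with a perfect matching $M$ of the half-edges that pairs colour $c$ with colour $\bar c$. In a *partial* configuration some half-edges may be unmatched. A *tree* is a configuration whose underlying multigraph is a tree. Every partial tree extends to a tree.

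For each $n$ in an infinite set, fix $n$ typed vertices that admit a matching. Let $X_n$ be their set of half-edges and $N=|X_n|$. Choose $M$ uniformly to obtain $G_n$. We assume that the fraction of half-edges with port $p$ tends to some $\beta_p\ge0$, and that each colour $c$ has limiting frequency $\beta_c>0$.

Let $\Omega$ be the space of trees $(T,x)$ rooted at a half-edge. Define a law $\mu$ on $\Omega$ as follows. The root has port $p$ with probability $\beta_p$. Recursively and independently, each unmatched half-edge of colour $c$ is joined to a new vertex, at a port $q$ of colour $\bar c$ chosen with probability $\beta_q/\beta_{\bar c}$. This law is the local limit of $G_n$, so it satisfies the mass transport principle [AL].

A function $f$ on $\Omega$ is *$r$-local* if it depends only on the ball of radius $r$ around the root's vertex. For a configuration $G$, let $f_G(x)$ be the value of $f$ on the universal cover rooted at a lift of $x$. We call $f_G$ an $r$-local function on $G$.

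**Operators.** Let $\mathcal D$ be the direct sum, over types, of the matrix algebras indexed by the ports of that type. It acts vertex by vertex on functions of half-edges. The matching acts by $(Mv)(x)=v(Mx)$.

Let $\mathcal A$ be the $*$-algebra of polynomials in $\mathcal D$ and $M$. It contains the adjacency operator, once each vertex is identified with one of its half-edges. It also contains multiplication by any local function, because words in $M$ and matrix units test which port lies at the end of a given path.

An element $a\in M_k(\mathcal A)$ acts as an operator $a_G$ on $\mathbb C^k$-valued functions on any configuration $G$. It also acts on $L^2(\mu;\mathbb C^k)$ by
$$(\kappa(a)f)(T,x)=(a_Tf_T)(x).$$
By mass transport, $\kappa$ is a $*$-representation. We have $a_Gf_G=(\kappa(a)f)_G$. For self-adjoint $a$, put
$$\Sigma(a)=\overline{\bigcup_{T\text{ tree}}\operatorname{spec}(a_T)},\qquad h(a)=\max\Sigma(a),$$
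where $a_T$ acts on $\ell^2$.

**Theorem 3.** Let $a\in M_k(\mathcal A)$ be self-adjoint, and put $a_n=a_{G_n}$.

1. For every $\varepsilon>0$ there is an $r$ such that, whp, $\langle v,a_nv\rangle\le(h(a)+\varepsilon)\|v\|^2$ for all $v$ orthogonal to the $r$-local functions.
2. If $\varphi$ is continuous and vanishes near $\Sigma(a)$, then $\varphi(\kappa(a))$ has finite rank and $\operatorname{Tr}\varphi(a_n)\to\operatorname{Tr}\varphi(\kappa(a))$ in probability.
3. If all $\beta_p>0$, then $\operatorname{spec}(a_n)\to\Sigma(a)\cup\operatorname{spec}\kappa(a)$ in Hausdorff distance, in probability.

The traces in part 2 are unnormalised. Thus the outliers converge with multiplicity, as in the "convergence in eigenvalues" of [CHS]. The theorem covers, for example, percolation on random lifts, and polynomials in random permutations together with diagonal projections.

Inner products on $X_n$, and on subsets $S\subset X_n$, are normalised by cardinality. On trees we use counting measure.

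## 3. Probabilistic input

Let $[f]_K$ denote the pointwise projection of $f$ onto the disc $\{|z|\le K\}$. This map is $1$-Lipschitz in $L^2$.

**Lemma 4.** Let $S$ be a set of coloured half-edges with $|S|\to\infty$, in which each colour has frequency bounded below. Let $M$ be a uniform colour-respecting matching of $S$. Let $(\overline Mg)(x)$ be the mean of $g$ on the colour opposite to that of $x$. If $E\subset\mathbb C^S$ is a deterministic subspace of dimension $o(|S|)$, then for every $K$,
$$Z(E,K):=\sup_{\substack{f,g\in E\\ \|f\|_S,\|g\|_S\le K}}\big|\langle[f]_K,(M-\overline M)[g]_K\rangle_S\big|\longrightarrow0$$
in probability.

*Proof.* For fixed $f,g$, the inner product has mean $O(K^2/|S|)$. Switching two pairs changes it by at most $8K^2/|S|$. Expose the pairs one at a time. By Azuma's inequality, its modulus exceeds a fixed $\eta>0$ with probability $O(e^{-c|S|})$, where $c=c(\eta,K)>0$. The ball of radius $K$ in $E$ has an $\eta$-net of size $e^{o(|S|)}$. A union bound gives $Z(E,K)\le(1+4K)\eta$ whp. ∎

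A *pencil* is an element $H=V+B\otimes M$ with $V\in M_k(\mathcal D)$ and $B\in M_k(\mathbb C)$ Hermitian. It is *rational* if its entries lie in $\mathbb Q+i\mathbb Q$. On a partial configuration we let $M$ vanish at unmatched half-edges. The norm of $H$ is always at most $C_H=\|V\|+\|B\|$. By compression,
$$H\preceq h(H)\quad\text{on every partial tree.}\tag{1}$$

A *branch* is a partial tree with exactly one unmatched half-edge, its root. A *probe* $\Gamma$ of radius $r$ assigns to each possible $r$-ball of a branch a linear functional of the $\mathbb C^k$-valued functions on that ball. The probes of radius $r$ form a finite-dimensional space.

Given a finite configuration $G$, cut each edge independently with probability $\theta$. Let $S$ be the set of cut half-edges, $G^S$ the resulting partial configuration, and $H^S$ the pencil on it.

For $x\in S$, define $(L_\Gamma u)(x)$ by applying $\Gamma$ to $u$ on the $r$-ball of $x$ in $G^S$, provided that ball is a tree containing no other element of $S$. Otherwise set $(L_\Gamma u)(x)=0$. Degrees are bounded, so
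$$\|L_\Gamma u\|_S\le C_\Gamma\,(N/|S|)^{1/2}\|u\|.\tag{2}$$
Let $E(G^S)\subset\mathbb C^S$ be the span of all $L_\Gamma u$, where $\Gamma$ has radius $r$ and $u$ lies in the spectral subspace of $H^S$ for $(h(H)+\varepsilon,\infty)$.

**Lemma 5.** The following hold for $G_n$, with convergence in probability.

* **(T1)** The empirical law of rooted balls of each radius converges to their law under $\mu$.
* **(T2)** For each integer $m\ge1$ there is $\alpha_m>0$ such that, whp, every set of $s\le\alpha_mn$ vertices spans at most $(1+1/m)s$ edges.
* **(T3)** For all rational pencils $H$, rationals $\varepsilon,\theta\in(0,1)$ and integers $r,K$, we have $\mathbb E_SZ(E(G_n^S),K)\to0$. Here $S$ carries the matching of $G_n$, and $\mathbb E_S$ averages over the cut only.

*Proof.* (T1) is standard. Explore the balls around two independent uniform half-edges. Only boundedly many pairs are exposed, so the balls are asymptotically independent with the stated law. Apply Chebyshev's inequality.

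For (T2), put $j=\lfloor(1+1/m)s\rfloor+1$. If $\alpha_m$ is small, any $j$ specified pairs are present with probability at most $(C/n)^j$. The expected number of bad sets of size $s$ is therefore at most
$$\binom ns\binom{Cs^2}{j}(C/n)^j\le\big(C'(s/n)^{1/m}\big)^s.$$
If $C'\alpha_m^{1/m}\le1/2$, the sum over $s\le\alpha_mn$ tends to zero by dominated convergence.

For (T3), write $h=h(H)$ and fix $\eta>0$. Choose a polynomial $q$ that is nonnegative on $[-C_H,C_H]$, at most $\eta$ on $[-C_H,h]$, and at least $1$ on $[h+\varepsilon,C_H]$. By (T1), all but $o(n)$ balls of any fixed radius in $G_n^S$ are trees. Hence (1) gives $\operatorname{Tr}q(H^S)\le k\eta N+o(n)$. So $H^S$ has $o(n)$ eigenvalues above $h+\varepsilon$, and $\dim E(G_n^S)=o(n)$ in probability.

Colour $c$ has $(\theta\beta_c+o(1))N$ elements in $S$. Conditionally on $G_n^S$, the space $E(G_n^S)$ is fixed and the matching of $S$ is uniform. Lemma 4 and the bound $Z\le2K^2$ give $\mathbb EZ\to0$, which implies (T3). ∎

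Call a deterministic sequence of configurations, along a subsequence of sizes, *typical* if it satisfies (T1) and (T3), and eventually satisfies (T2) for each $m$. Subsequences of typical sequences are typical. There are countably many conditions, so a diagonal choice gives the following.

**Selection principle.** If events $\mathcal E_{j,n}$ satisfy $\limsup_n\mathbb P(\mathcal E_{j,n})>0$ for each $j$, then there is a typical sequence with $G_{n_j}\in\mathcal E_{j,n_j}$.

## 4. Outlier eigenvectors are local

**Proposition 6.** Let $(G_n)$ be typical, let $H$ be a rational pencil, and let $\lambda>h=h(H)$. There are no unit vectors $v_n$ such that $\|(H_{G_n}-\lambda)v_n\|\to0$ and $\langle f_{G_n},v_n\rangle\to0$ for every local $f$.

Suppose such vectors exist. We derive a contradiction in five steps.

### Step 1. Uniform integrability

We first show that $H\preceq h+o(1)$ on any induced partial configuration $Y$ with $o(n)$ vertices.

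If a finite connected partial configuration has exactly one cycle, then $H\preceq h$ on it. Indeed, its universal cover is a $\mathbb Z$-cover. Lift a vector to $L$ consecutive fundamental domains, apply (1), divide by $L$, and let $L\to\infty$.

Now fix $m$ and take $m$ copies of each edge of $Y$. By (T2) and Hall's theorem, we can assign each copy to an endpoint so that each vertex receives at most $m+1$ copies. Apply König's edge-colouring theorem to the resulting bipartite multigraph between edges and vertices. It yields edge sets $Y_0,\dots,Y_m$ such that each edge lies in exactly $m$ of them, and the edges within each set are assigned distinct endpoints. Each component of $Y_i$ then has at most one cycle. Therefore
$$H_Y=\frac1{m+1}\sum_{i=0}^mH_{Y_i}+\frac{B\otimes M_Y}{m+1}\preceq h+\frac{\|B\|}{m+1},$$
which proves the claim.

Let $Y_n$ be any sets of $o(n)$ vertices, and put $\phi=(1-\operatorname{dist}(\cdot,Y_n)/L)_+$. Then $\phi v_n$ is supported on $o(n)$ vertices, and $\|[H,\phi]\|\le\|B\|/L$. Thus
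$$(\lambda-h-o(1))\|\phi v_n\|\le\|(\lambda-H)\phi v_n\|\le o(1)+\|B\|/L.$$
Since $L$ is arbitrary, $\|1_{Y_n}v_n\|\to0$. So the functions $|v_n|^2$ are uniformly integrable.

### Step 2. The local limit

Pass to a subsequence along which $G_n$, marked by $v_n$ and rooted at a uniform half-edge, converges locally in law to $(T,x,v)$. Then $(T,x)$ has law $\mu$, and the marked tree satisfies mass transport. By Step 1, local statistics that are linear or quadratic in $v_n$ converge in mean. Writing $\mathbb E_T$ for expectation given $(T,x)$, we obtain
$$H_Tv=\lambda v\ \text{ pointwise},\qquad\mathbb E|v(x)|^2=1,\qquad\mathbb E_Tv=0.\tag{3}$$

The ports give every half-edge of $T$ a unique address from the root. Moving the root along a fixed address is a measure-preserving partial bijection. So identities proved at the root, including identities for $\mathbb E_T$, hold at every half-edge.

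### Step 3. Messages

For a half-edge $x$ of $T$, let $T_x$ be the branch containing $x$ after the edge $\{x,Mx\}$ is cut. Put
$$R=(\lambda-H_T)^{-1},\qquad R^x=(\lambda-H_{T_x})^{-1},\qquad\gamma_x=R^x(x,x).$$
By (1), these all have norm at most $(\lambda-h)^{-1}$. If $w\in\ell^2$ and $(\lambda-H)w=s$ at the half-edges of $T_x$, then
$$w=R^xs+R^x(\cdot,x)\,B\,w(Mx)\quad\text{on }T_x.\tag{4}$$

Define a function $u^x$ on $T_x$, and a *message* $m_x$, by
$$u^x=v-R^x(\cdot,x)Bv(Mx),\qquad m_x=u^x(x)=v(x)-\gamma_xBv(Mx).$$
Write $y\sim x$ if $y\ne x$ is a half-edge at the same vertex as $x$. For such $y$, apply (4) on $T_{My}$ to the columns of $R^x(\cdot,x)$. This gives $R^x(z,x)=R^{My}(z,My)BR^x(y,x)$ for $z\in T_{My}$. Taking adjoints, and separately taking $z=My$, we get
$$R^x(x,z)=R^x(x,y)BR^{My}(My,z)\qquad(z\in T_{My}),\tag{5}$$
$$m_{My}=u^x(My)-\gamma_{My}Bu^x(y).\tag{6}$$

We also have the recursion
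$$m_x=\sum_{y\sim x}R^x(x,y)B\,m_{My}.\tag{7}$$
To see this, define $w\in\ell^2(T_x)$ to equal $v$ at the vertex of $x$, and to equal $R^{My}(\cdot,My)Bv(y)$ on each $T_{My}$ with $y\sim x$. By (3), $(\lambda-H_{T_x})w$ equals $Bv(Mx)$ at $x$, equals $Bm_{My}$ at each $y\sim x$, and vanishes elsewhere. Apply $R^x$ and evaluate at $x$.

### Step 4. Incoming messages are uncorrelated

Let $\Gamma_1,\Gamma_2$ be probes of radius $r$. Let $F_i(x)$ be the result of applying $\Gamma_i$ to $u^x$ on $T_x$. We claim that
$$\mathbb E\big[\overline{F_1(x)}\,F_2(Mx)\big]=0.\tag{8}$$
In this step, $C$ and the constants in $O(\cdot)$ are independent of the parameters $\eta,\theta,K$.

Choose a rational $\varepsilon\in(0,1)$ with $h+\varepsilon<\lambda$, and put
$$g(s)=\frac1{\lambda-\min(s,h+\varepsilon)},\qquad\chi(s)=1-(\lambda-s)g(s).$$
Then $\chi=0$ on $(-\infty,h+\varepsilon]$. Fix $\eta\in(0,1)$ and a real polynomial $\tilde g$ within $\eta$ of $g$ on $[-C_H,C_H]$. Let $\theta>0$ be a small rational, to be chosen in terms of $\eta$.

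Under the random cut, empirical averages of bounded local statistics have variance $O(1/n)$. Together with (T3), this lets us choose deterministic cuts $S=S_n$ with two properties:

* $Z(E(G_n^S),K)\to0$ for every integer $K$;
* $(G_n,v_n,S_n)$ converges locally to $(T,x,v,S)$, where the edges of $T$ are cut independently with probability $\theta$, given $(T,x,v)$.

*Approximation by a small subspace.* Let $b_n=(H-H^S)v_n$, so that $b_n(x)=1_S(x)Bv_n(Mx)$. By uniform integrability, $\|b_n\|^2\le(\theta+o(1))\|B\|^2$. Put
$$u_n=\chi(H^S)v_n,\qquad\tilde u_n=v_n-\tilde g(H^S)b_n.$$
Since $(\lambda-H^S)v_n=b_n+o(1)$, we have $u_n=v_n-g(H^S)b_n+o(1)$. Hence $\|u_n-\tilde u_n\|\le C\eta\sqrt\theta+o(1)$.

Set $f_i=L_{\Gamma_i}u_n$ and $\tilde f_i=L_{\Gamma_i}\tilde u_n$. As $|S|/N\to\theta$, the bound (2) gives
$$f_i\in E(G_n^S),\qquad\|f_i-\tilde f_i\|_S\le C\eta+o(1).\tag{9}$$

*Identification of the limit.* The value $\tilde f_i(x)$ is a linear function of $v_n$ on a ball of bounded radius. Its coefficients are determined by that ball and its cuts. Let $\tilde F_i(x)$ be the same statistic of $(T,x,v,S)$.

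Condition on $x\in S$. If no other edge of the ball is cut, then $\tilde F_i(x)$ is $\Gamma_i$ applied to $v-\tilde g(H_{T_x})(\cdot,x)Bv(Mx)$. By (1), $\|\tilde g(H_{T_x})-R^x\|\le\eta$. So on this event, $|\tilde F_i(x)-F_i(x)|\le C\eta|v(Mx)|$. The complementary event has probability at most $C_\eta\theta$, given $(T,x,v)$. Therefore
$$\mathbb E\big[|\tilde F_i(x)-F_i(x)|^2\,\big|\,x\in S\big]\le C\eta^2+C'_\eta\theta.$$
Choose $\theta$ so that $C'_\eta\theta\le\eta^2$.

By (3), $\mathbb E_TF_i=0$. So the mean of $\tilde f_i$ on each colour class is $O(\eta)+o(1)$. The event $x\in S$ is independent of $(T,x,v)$ and invariant under $x\mapsto Mx$. It follows that
$$\langle\tilde f_1,(M-\overline M)\tilde f_2\rangle_S=\mathbb E\big[\overline{F_1(x)}F_2(Mx)\big]+O(\eta)+o(1).\tag{10}$$

*Decoupling.* For large $n$, the norms $\|f_i\|_S$ and $\|\tilde f_i\|_S$ are at most $C$. With $\eta,\theta$ fixed, the functions $|\tilde f_i|^2$ are uniformly integrable on $S$. Choose an integer $K\ge C$ with $\|\tilde f_i-[\tilde f_i]_K\|_S\le\eta$ for large $n$.

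By (9), $\|\tilde f_i-[f_i]_K\|_S\le C\eta+o(1)$. The left side of (10) therefore has modulus at most $Z(E(G_n^S),K)+C\eta+o(1)$. Let $n\to\infty$ and then $\eta\to0$. This proves (8).

Now fix two ports of one type, and work on the event that $x$ and $y\sim x$ have these ports. By (6), a coordinate of $m_{My}$ times a local function of $T_x$ is an $L^2$-limit of statistics $F_1(x)$. Here we use that $\gamma_{My}$ is a uniform limit of local functions, by polynomial approximation. A coordinate of $m_{Mx}$ times a local function of $T_{Mx}$ is a statistic $F_2(Mx)$. Products of local functions of the two branches generate the $\sigma$-field of $(T,x)$. So (8) yields
$$\mathbb E_T\big[m_{Mx}\,m_{My}^*\big]=0\qquad(y\sim x).\tag{11}$$

### Step 5. Contraction

Put $\partial_0(x)=\{y:y\sim x\}$ and $\partial_{\ell+1}(x)=\bigcup_{y\in\partial_\ell(x)}\partial_0(My)$. Substitute (7) into itself repeatedly. At each substitution the coefficients are functions of $T$, so the cross terms vanish by (11). The coefficients multiply according to (5). Hence, for every $\ell$,
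$$\mathbb E|m_x|^2=\mathbb E\sum_{y\in\partial_\ell(x)}|R^x(x,y)Bm_{My}|^2=\mathbb E\sum_{x:\,y\in\partial_\ell(x)}|R^x(x,y)Bm_{My}|^2.\tag{12}$$
The second equality is mass transport, and $y$ is the root in the last expression.

Let $w=R(\cdot,y)Bm_{My}$. Then $w\in\ell^2$ and $\mathbb E\|w\|^2<\infty$. For $y\in\partial_\ell(x)$, identity (4) gives
$$R^x(x,y)Bm_{My}=w(x)-\gamma_xBw(Mx).$$
The last sum in (12) is thus at most $C\sum_{\operatorname{dist}(z,y)\ge\ell}|w(z)|^2$. Its expectation tends to zero as $\ell\to\infty$, by dominated convergence. So all messages vanish.

Finally, define $w'\in\ell^2(T)$ to be $R^x(\cdot,x)Bv(Mx)$ on $T_x$ and $R^{Mx}(\cdot,Mx)Bv(x)$ on $T_{Mx}$. Since $m_x=m_{Mx}=0$, it agrees with $v$ at $x$ and at $Mx$. It follows that $(\lambda-H_T)w'=0$. As $\lambda>h$, we get $w'=0$, and so $v(x)=0$ almost surely. This contradicts (3) and proves Proposition 6. ∎

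## 5. Proof of Theorem 3

Fix a typical sequence and a nonprincipal ultrafilter on its indices. Let $\mathcal H$ be the Hilbert space ultraproduct of the spaces $\ell^2(X_n)$, and let $\pi$ be the induced representation of $\mathcal A$.

By (T1), the map $f\mapsto(f_{G_n})$ on local functions extends to an isometry from $L^2(\mu)$ onto a closed subspace $\mathcal L\subset\mathcal H$. This subspace is invariant, so $\pi=\kappa\oplus\pi^\perp$ on $\mathcal L\oplus\mathcal L^\perp$.

**Proposition 7.** For every self-adjoint $a\in M_k(\mathcal A)$, we have $\operatorname{spec}\pi^\perp(a)\subset\Sigma(a)$.

*Proof.* Let $H$ be a rational pencil, and suppose $\lambda>h(H)$ lies in $\operatorname{spec}\pi^\perp(H)$. Take approximate eigenvectors for $\lambda$. The local functions have a countable spanning set, so a diagonal choice among their representatives gives vectors forbidden by Proposition 6. Thus $\pi^\perp(H)\preceq h(H)$. By continuity this holds for all pencils, of all sizes $k$.

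We now use Pisier's argument [P]. Let $\rho$ be the direct sum of the representations of $\mathcal A$ on all trees, so that $\Sigma(a)=\operatorname{spec}\rho(a)$. Applying the bound to $-H$ shows that $\rho(H)\succeq0$ implies $\pi^\perp(H)\succeq0$. Hence $\rho(b)\mapsto\pi^\perp(b)$ is a well-defined unital completely positive map on $\rho(\mathcal D+\mathbb CM)$.

By Arveson's theorem, it extends to a unital completely positive map on the $C^*$-algebra generated by $\rho(\mathcal A)$. A unitary whose image is unitary lies in the multiplicative domain of such a map. (See [Pa] for both facts.) This applies to $M$ and to the unitaries of $\mathcal D$, which generate the algebra. So the extension is a unital $*$-homomorphism taking $\rho(a)$ to $\pi^\perp(a)$, and it cannot enlarge spectra. ∎

*Part 1.* Suppose it fails for some $\varepsilon$. The selection principle gives a typical sequence and unit vectors $v_j$, orthogonal to the $j$-local functions, with $\langle v_j,a_{n_j}v_j\rangle>h(a)+\varepsilon$. They define a unit vector of $(\mathcal L^\perp)^k$, contradicting Proposition 7.

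*Part 2.* Work along any typical sequence. Let $E_n$ be the spectral subspace of $a_n$ for $\operatorname{supp}\varphi$. Choose a continuous $\chi$ equal to $1$ on $\operatorname{supp}\varphi$ and to $0$ on $\Sigma(a)$. The ultraproduct of the $E_n$ lies in the range of $\chi(\pi(a))$. By Proposition 7, that range lies in the separable space $\mathcal L^k$.

An ultraproduct of Hilbert spaces whose dimensions tend to infinity is not separable. Hence $\dim E_n$ is bounded along the ultrafilter. So $\varphi(\pi(a))=\varphi(\kappa(a))\oplus0$ has finite rank, and its trace is the ultralimit of $\operatorname{Tr}\varphi(a_n)$. If convergence in probability failed, the selection principle would give a typical sequence contradicting this.

*Part 3.* Apply part 2 to nonnegative bump functions. Whp no eigenvalue lies outside a given neighbourhood of $\Sigma(a)\cup\operatorname{spec}\kappa(a)$, and each point of $\operatorname{spec}\kappa(a)\setminus\Sigma(a)$ is approached by eigenvalues. Each point of $\Sigma(a)$ has finitely supported approximate eigenvectors on trees. When all $\beta_p>0$, every finite ball of a tree occurs in $G_n$ whp, so these vectors can be copied into $G_n$. Compactness finishes the proof. ∎

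## 6. Proof of Theorem 1 and Corollary 2

First let the degrees be bounded. Use one colour, with one type for each degree. Let $Q\in\mathcal D$ average over the half-edges at each vertex. Let $W\in\mathcal D$ act at a vertex of degree $j$ as multiplication by
$$w(j)=\frac1t+\frac{t-1/t}{j}=\frac{t+(j-1)/t}{j}.$$
Let $J$ be the projection onto the constants. Lifting functions from vertices to half-edges turns Theorem 1 into the assertion that whp
$$|\langle f,(M-J)f\rangle|\le\langle f,Wf\rangle+\varepsilon\|f\|^2\quad\text{whenever }Qf=f.\tag{13}$$

Proposition 7 will control the part of $f$ orthogonal to the local functions. The next lemma controls the local part.

**Lemma 8.** In $L^2(\mu)$, inequality (13) holds with $\varepsilon=0$.

*Proof.* The branches $T_x$ and $T_{Mx}$ are independent and identically distributed. Thus $L^2(\mu)=\mathcal K\otimes\mathcal K$, where $\mathcal K$ is the $L^2$ space of one branch, and $M$ swaps the factors.

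A branch consists of the degree $j$ of its first vertex, the port $p$ of its root, and $j-1$ independent sub-branches. Let $\mathcal F_0$ be trivial. Let $\mathcal F_{\ell+1}$ be generated by $(j,p)$ and the $\mathcal F_\ell$-information in the sub-branches. Define the depth operator $\Lambda$ on $\mathcal K$ to be $0$ on constants and $\ell$ on $L^2(\mathcal F_\ell)\ominus L^2(\mathcal F_{\ell-1})$.

Put $\Lambda'=\Lambda\otimes1$ and $\Lambda''=1\otimes\Lambda$. Let $P_>$, $P_<$ and $P_=$ be the joint spectral projections for $\Lambda'>\Lambda''$, for $\Lambda'<\Lambda''$, and for $\Lambda'=\Lambda''\ge1$. Their sum is $1-J$. The swap exchanges the first two and preserves the third. With $P=P_<+P_=$, and using $t\ge1$,
$$|\langle f,(M-J)f\rangle|\le2\|P_>f\|\|P_<f\|+\|P_=f\|^2\le\frac1t\|f\|^2+\Big(t-\frac1t\Big)\|Pf\|^2.\tag{14}$$

Now decompose $L^2(\mu)$ in a second way. Given $(j,p)$, the $j$ branches beyond the ports of the root vertex are independent. So
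$$L^2(\mu)=\bigoplus_j\bigoplus_{p=1}^j\mathcal K^{\otimes j},$$
where the summand $(j,p)$ has a weight $b_j$ independent of $p$. Let $\Lambda_q$ be the depth operator on the $q$-th factor. On this summand $\Lambda''=\Lambda_p$. For $\ell\ge0$, the definition of $\mathcal F_{\ell+1}$ gives $1_{\{\Lambda'\le\ell+1\}}=\prod_{q\ne p}1_{\{\Lambda_q\le\ell\}}$. Therefore $P$ acts on this summand as
$$E_p=\sum_{\ell\ge0}1_{\{\Lambda_p=\ell+1\}}\prod_{q\ne p}1_{\{\Lambda_q\le\ell\}}.$$

The projections $E_1,\dots,E_j$ on $\mathcal K^{\otimes j}$ are mutually orthogonal, because at most one factor has strictly largest depth. If $Qf=f$, its component $f_j$ in the summand $(j,p)$ does not depend on $p$. Hence
$$\|Pf\|^2\le\sum_jb_j\|f_j\|^2,\qquad\|f\|^2=\sum_jjb_j\|f_j\|^2.$$
Substituting into (14) gives the bound $\sum_jjb_jw(j)\|f_j\|^2=\langle f,Wf\rangle$. ∎

*Proof of Theorem 1.* On any tree, choose a root vertex. For a child $i$ with parent $i'$, we have $2|f(i)f(i')|\le t|f(i)|^2+t^{-1}|f(i')|^2$. Summing over edges shows that $Q(\pm M-W)Q\preceq0$ on every tree. By Proposition 7, the same holds on $\mathcal L^\perp$, where $J=0$.

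The operators $Q,M,W,J$ all preserve $\mathcal L$ and $\mathcal L^\perp$. Together with Lemma 8, this gives (13) with $\varepsilon=0$ on all of $\mathcal H$.

Suppose (13) failed with probability not tending to zero. Pass to a subsequence on which this probability is bounded below and the degree frequencies converge. Then select a typical sequence of failures. The violating unit vectors contradict the inequality on $\mathcal H$. This proves the theorem for bounded degrees.

For arbitrary degrees, fix an integer $K$. Split each vertex of degree at least $2K$ into vertices with degrees in $[K,2K)$, keeping the same matching. The result is a bounded-degree configuration model. A function constant on each original vertex is constant on each new one. The splitting increases $W$ by at most $t/K$. So (13) holds whp for the original graph, with error $\varepsilon+t/K$. Both terms can be made arbitrarily small. ∎

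*Proof of Corollary 2.* For part 1, take $t=\sqrt{\delta-1}$ and conjugate by $D^{-1/2}$. The rank-one term removes exactly the eigenvalue $\omega_1$, and $w(j)\le w(\delta)=2\sqrt{\delta-1}/\delta$ for $j\ge\delta$.

For part 2, take $t=\sqrt{\Delta-1}$ and use interlacing for a positive rank-one perturbation. For part 3, take $t=\sqrt{\delta-1}>1$ and small $\varepsilon$. Then
$$D-A+\frac{\mathbf d\mathbf d^{\mathsf T}}N\succeq\Big(1-\frac1t-\varepsilon\Big)D-\Big(t-\frac1t\Big)I\succeq\big(\delta-2\sqrt{\delta-1}-\varepsilon\delta\big)I,$$
and interlacing applies again.

For sharpness, let $j$ be the extreme degree. Apply (T1), along subsequences, to the split graph with $K>j$. For each $r$, whp there are two disjoint, nonadjacent copies of the $r$-ball of the $j$-regular tree, all of whose vertices have degree $j$ in the graph. The top adjacency eigenvalue of this ball tends to $2\sqrt{j-1}$ as $r\to\infty$. The min–max principle gives the matching bounds.

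Finally, Lemma 8 and its proof are unchanged if the vertices carry independent uniform labels, each revealed together with $(j,p)$. Functions on the Bernoulli graphing, with its degree-biased measure, lift isometrically to functions with $Qf=f$. Its Markov operator has quadratic form $\langle f,Mf\rangle$. So its norm on mean-zero functions is at most $2\sqrt{\delta-1}/\delta$. The tree almost surely contains arbitrarily large $\delta$-regular balls, so its spectral radius is at least this number. The spectral radius of the tree is at most that of the graphing [JT, Theorem 1.2]. Hence the two are equal, which is the Ramanujan property. ∎

## 7. Local algorithms solve the bisection SDP

For $G\sim G(n,d/n)$, let
$$\mathrm{SDP}(G)=\max\ \frac1n\sum_{i,j}\Big(A_{ij}-\frac dn\Big)\langle u_i,u_j\rangle,$$
where the $u_i$ are unit vectors in a real Hilbert space.

A *local algorithm* gives the vertices independent random seeds. It outputs $F_i\in\mathbb R^k$ as a function of the seeded ball of fixed radius around $i$, with $k$ fixed. We require $\mathbb E|F_i|^2=1$, the expectation being over the seeds. The inner products $\mathbb E\langle F_i,F_j\rangle$ then form a feasible solution.

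Fan and Montanari [FM] ask whether local algorithms solve this program. For $d\ge1$, they show that its value is asymptotically between $2\sqrt d\,(1-\frac1{d+1})$ and $2\sqrt d\,(1-\frac1{2d})$. Their lower bound, and a sharper implicit one, come from local algorithms with $k=1$. We close the gap by allowing any fixed $k$. We do not claim that $k=1$ suffices.

**Theorem 9.** For every $d>0$, $\mathrm{SDP}(G)$ converges in probability to a constant $s(d)$. For every $\varepsilon>0$, some local algorithm achieves at least $s(d)-\varepsilon$ whp.

*Proof.* **Truncation.** Call a vertex *ordinary* if its degree is at most $\Delta$. Let $\Phi$ be the objective restricted to ordinary vertices, with $n$ replaced by their number. Whp this changes the objective uniformly by at most some $\varepsilon_\Delta$, where $\varepsilon_\Delta\to0$ as $\Delta\to\infty$. It suffices to prove the theorem for $\Phi$ and each fixed $\Delta$.

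Given its degrees, $G$ is a configuration model conditioned to be simple. That event has probability bounded below, by [J]. Split the non-ordinary vertices into leaves of a special type. Attach a dummy leaf to each ordinary vertex through a new pair of colours, and identify the vertex with its half-edge towards that leaf. We are now in the setting of §2. An algorithm can generate the random port orders from its seeds.

From now on $A$ is the adjacency operator between ordinary vertices, and expectations on the tree refer to an ordinary root $o$.

**Duality.** Consider local rules $F$ for which $w=\mathbb E_T|F_o|^2$ is finite but not necessarily $1$. Put
$$\operatorname{Val}(F)=\mathbb E\sum_jA_{oj}\langle F_o,F_j\rangle-d\,|\mathbb EF_o|^2,\qquad s=\sup_{w\equiv1}\operatorname{Val}(F).$$
By local convergence, local algorithms achieve values arbitrarily close to $s$. We must show that $\max\Phi\le s+o(1)$.

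Replace $F$ by $F/\sqrt w$, and by a fixed unit vector where $w=0$. Since $|\sqrt{ww'}-1|\le|w-1|+|w'-1|$, we obtain
$$\operatorname{Val}(F)-C\,\mathbb E|w-1|\le s,\qquad C=2(\Delta+d).$$
The pairs $(w,\operatorname{Val}(F))$ form a convex cone, by scaling and concatenating outputs. Apply Sion's minimax theorem on the weak-$*$ compact ball of radius $C$ in $L^\infty$. It gives a function $\nu$ of the rooted tree, with $|\nu|\le C$, such that $\operatorname{Val}(F)-\mathbb E[\nu(w-1)]\le s$ for all $F$. By scaling,
$$\mathbb E\nu\le s,\qquad\operatorname{Val}(F)\le\mathbb E[\nu w].\tag{15}$$

Take $F_i=\sum_j\xi_j(i)z_j$, where the $z_j$ are independent signs and $\xi_j$ is a locally chosen vector supported near $j$. By mass transport, (15) gives $\mathbb E\langle\xi_o,(A-\nu)\xi_o\rangle\le0$. Let $\xi_o$ be a fixed rational vector on a given ball shape, times the indicator of a local event. Local events approximate all events, and there are countably many such vectors. Hence $A-\nu\preceq0$ on almost every tree.

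**A local certificate.** Fix $\varepsilon>0$ and an integer $m\ge\Delta/\varepsilon$. Approximate $\nu$ in $L^1$ by a local $\nu_1$ with $|\nu_1|\le C$. Call an $m$-ball *bad* if $A-\nu_1\preceq\varepsilon$ fails on it. Almost surely, a bad ball contains a vertex where $|\nu-\nu_1|>\varepsilon$.

Let $\nu'=C$ on all vertices of bad balls, and $\nu'=\nu_1$ elsewhere. Then $\nu'$ is local, and $\mathbb E|\nu-\nu'|\le\varepsilon$ if the first approximation is close enough. Also $a:=A-\nu'\preceq\varepsilon$ on every $m$-ball of every tree.

Root a tree and delete every $m$-th level of edges. Each remaining piece lies in an $m$-ball. Averaging over the $m$ choices of levels gives $h(a)\le\varepsilon+\Delta/m\le2\varepsilon$.

**Transfer to the graph.** Let $u$ be any feasible solution. Let $\Pi_r$ be the projection onto $r$-local functions, which averages over vertices with the same $r$-ball in the universal cover. Choose $r_0$ at least as large as both the radius of $\nu'$ and the radius given by Theorem 3(1) for $a$ and $\varepsilon$. By orthogonality, some $r\in[r_0,r_0+\varepsilon^{-2}]$ has $\|(\Pi_{r+1}-\Pi_r)u\|\le\varepsilon$.

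Write $u=f+g$ with $f=\Pi_ru$. Then $|f|\le1$ pointwise and $g$ has mean zero. With averages and inner products taken over ordinary vertices,
$$\Phi(u)=\big(\langle f,af\rangle-d\,|\operatorname{avg}f|^2\big)+2\langle g,af\rangle+\langle g,ag\rangle+\operatorname{avg}\nu'.$$
We bound the four terms in order.

* Apply (15) to the deterministic rule $f$, extended by zero to ball types that do not occur. The first term is at most $\varepsilon+o(1)$. The error is uniform in $u$, because only finitely many ball types are involved.
* The function $af$ is $(r+1)$-local, so the second term is at most $2(\Delta+C)\varepsilon$.
* The third term is at most $3\varepsilon$, by Theorem 3(1) applied to each coordinate of $g$.
* The last term is at most $s+\varepsilon+o(1)$.

Since $\varepsilon$ is arbitrary, $\max\Phi\le s+o(1)$ in probability. ∎

## References

[AL] D. Aldous, R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007).

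[B] C. Bordenave, *A new proof of Friedman's second eigenvalue theorem and its extension to random lifts*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[BC] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).

[BHY] R. Bauerschmidt, J. Huang, H.-T. Yau, *Local Kesten–McKay law for random regular graphs*, Comm. Math. Phys. 369 (2019).

[BLM] C. Bordenave, M. Lelarge, L. Massoulié, *Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs*, Ann. Probab. 46 (2018).

[Bo] L. Bowen, *Strong convergence of the degree regular block model by the polynomial method*, arXiv:2612.17118.

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

[C] S. Coste, *The spectral gap of sparse random digraphs*, arXiv:1708.00530.

[CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, *A new approach to strong convergence*, Ann. of Math. 203 (2026).

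[CHS] B. Collins, T. Hasebe, N. Sakuma, *Free probability for purely discrete eigenvalues of random matrices*, arXiv:1512.08975.

[DM] A. Dogon, G. Maor, *Strong convergence for zig-zag products and typical spectra of irregular graphs*, arXiv:2611.09732.

[F] J. Friedman, *A proof of Alon's second eigenvalue conjecture and related problems*, Mem. Amer. Math. Soc. 195 (2008).

[FM] Z. Fan, A. Montanari, *How well do local algorithms solve semidefinite programs?*, arXiv:1610.05350.

[HMY] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, arXiv:2412.20263.

[J] S. Janson, *The probability that a random multigraph is simple*, Combin. Probab. Comput. 18 (2009).

[JT] H. Jardón-Sánchez, L. M. Tóth, *Skeletons and spectra: Bernoulli graphings are relatively Ramanujan*, arXiv:2510.13323.

[P] G. Pisier, *A simple proof of a theorem of Kirchberg and related results on C\*-norms*, J. Operator Theory 35 (1996).

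[Pa] V. Paulsen, *Completely Bounded Maps and Operator Algebras*, Cambridge University Press, 2002.

[S] D. Shlyakhtenko, *Free probability of type-B and asymptotics of finite-rank perturbations of random matrices*, Indiana Univ. Math. J. 67 (2018).
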